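\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{paralist}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bt}{\mathbf t}

\title[Maximal oscillatory integrals in $L\sqrt{\log L}$]{Maximal Monomial Oscillatory Integrals and Critical Bochner--Riesz Means in $L\sqrt{\log L}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For non-integer $\alpha>0$, the maximally modulated Hilbert transform
\[
\sup_{\lambda\in\R}\,\sup_{\epsilon>0}\Bigl|\int_{|y|>\epsilon}f(x-y)\frac{e^{2\pi i\lambda|y|^\alpha}}{y}\,dy\Bigr|
\]
satisfies a weak-type estimate on $L\sqrt{\log L}$. So does the maximal Bochner--Riesz operator at the critical index, in every dimension $n\ge2$. Hence multiple Fourier series of functions in $L\sqrt{\log L}$ are summable almost everywhere at the critical index. Earlier results, beginning with Stein (1958), required at least $L\log L$. For lacunary $\lambda$ and any $\alpha\neq1$ we prove an $L\log\log L$ estimate. This is sharp for $\alpha=2$, and settles the lacunary case of a question of Fragkos, Krause and Lacey.
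\end{abstract}

\maketitle

\section{Introduction}

The simplest of the oscillatory singular integrals of Ricci and Stein \cite{RS} is the Hilbert transform with a monomial phase. Write $e(t)=e^{2\pi it}$, and for $\alpha>0$ let $[y]^\alpha$ denote either $|y|^\alpha$ or $\operatorname{sgn}(y)|y|^\alpha$. For $\Lambda\subset\R$ put
\[
H_{\alpha,\Lambda}f(x)=\sup_{\lambda\in\Lambda}\sup_{\epsilon>0}\Bigl|\int_{|y|>\epsilon}f(x-y)\,e(\lambda[y]^\alpha)\frac{dy}{y}\Bigr|.
\]
For integer $\alpha$ and a single $\lambda$, Krause and Lacey \cite{KL1,KL2} proved a sparse bound for this operator. It implies weak type $(1,1)$, extending the theorem of Chanillo and Christ \cite{CC} to maximal truncations. The $L^p$ theory of the supremum over all $\lambda$ is due to Stein and Wainger \cite{SW}, and to Guo \cite{Guo} for fractional $\alpha$.

Near $L^1$, the supremum over $\lambda$ has a cost. Say that a sublinear operator $T$ has a \emph{$\Theta$-bound} if
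\[
|\{|Tf|>t\}|\le C\int\Theta(|f|/t)\,dx,\qquad t>0.
\]
For the quadratic phase without truncations, Fragkos, Krause and Lacey proved the following.

\begin{thm}\label{t:FKL}\cite{FKL}
Let $[y]^\alpha=y^2$. The supremum over $\lambda\in\R$ has an $L\log L$ bound. The supremum over $\lambda\in2^\Z$ has an $L(\log\log L)^2\log\log\log\log L$ bound. Neither has a $\Theta$-bound for a Young function with $\Theta(u)=o(u\log\log u)$.
\end{thm}

They ask for the precise endpoint, and in particular whether it is $L\log\log L$.

A much older problem has the same form. On $\R^n$ or $\T^n$, the Bochner--Riesz means at the critical index are defined by
\[
\widehat{B_Rf}(\xi)=\bigl(1-|\xi|^2/R^2\bigr)_+^{(n-1)/2}\,\widehat f(\xi),\qquad B_*f=\sup_{R>0}|B_Rf|.
\]
The kernel of $B_R$ is essentially $e(\pm R|y|)|y|^{-n}$. For $n=1$ these means are the partial sums, and since Bochner \cite{Bo} they have served as the analogue of the partial sums for $n\ge2$. Each $B_R$ is of weak type $(1,1)$, by Christ \cite{Ch}. For pointwise convergence, the classical results are these.

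\begin{thm}\label{t:Stein}\cite{St58,St61b,Su}
Let $n\ge2$. If $f\in L(\log L)^2(\T^n)$, or even $f\in L\log L\log\log L(\T^n)$, then $B_Rf\to f$ almost everywhere. For some $f\in L^1(\T^n)$ the means diverge almost everywhere.
\end{thm}

In both problems the logarithm counts scales. A function of height $2^N$ can resonate with the kernel on about $N$ dyadic scales before $L^2$ estimates take effect. To our knowledge, no argument has lowered the power of this logarithm in either problem. We lower it to $1/2$ when the phase is not locally a polynomial. Put
\[
\Phi(u)=u\sqrt{\log(e+u)},\qquad \Psi(u)=u\log\log(e^e+u).
\]

\begin{thm}\label{t:BR}
For $n\ge2$, the operator $B_*$ has a $\Phi$-bound, on $\R^n$ and on $\T^n$. In particular, $B_Rf\to f$ almost everywhere whenever
\[
\int|f|\sqrt{\log(e+|f|)}\,dx<\infty.
\]
\end{thm}

\begin{thm}\label{t:H}
\textup{(a)} If $\alpha>0$ is not an integer, then $H_{\alpha,\R}$ has a $\Phi$-bound.

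\textup{(b)} If $\alpha>0$ and $\alpha\ne1$, then $H_{\alpha,2^\Z}$ has a $\Psi$-bound.
\end{thm}

By Theorem~\ref{t:FKL}, part (b) identifies $L\log\log L$ as the exact endpoint for the lacunary quadratic operator. Theorem~\ref{t:BR} also improves Stein's bound $o(\log R)$ for integrable functions \cite{St61a} by a power.

\begin{corollary}\label{c:growth}
If $n\ge2$, $f\in L^1(\T^n)$ and $\gamma>1/2$, then $B_Rf(x)=o((\log R)^\gamma)$ almost everywhere.
\end{corollary}

For comparison, in dimension one convergence in $L\log L$ was announced only recently \cite{OAI}, and Konyagin's examples \cite{Ko} rule out every power of the logarithm below $1/2$.

Both theorems come from an estimate in which the scales are summed in absolute value. Fix $\psi\in C_c^\infty(\R^n)$ supported in $\{1/4\le|y|\le1\}$, put $\psi_j(y)=2^{-jn}\psi(2^{-j}y)$, and define
\begin{gather*}
T_{\lambda,j}f(x)=\int e(\lambda|y|^\alpha)\psi_j(y)f(x-y)\,dy,\\
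\mathcal T_\Lambda f=\sup_{\lambda\in\Lambda}\ \sum_{j\,:\,|\lambda|2^{j\alpha}>1}|T_{\lambda,j}f|.
\end{gather*}
Call $\alpha>0$ \emph{non-polynomial} if $n=1$ and $\alpha\notin\Z$, or if $n\ge2$ and $\alpha\notin2\Z$.

\begin{thm}[Main Theorem]\label{t:main}
\textup{(a)} If $\alpha$ is non-polynomial, then $\mathcal T_\R$ has a $\Phi$-bound.

\textup{(b)} If $n=1$ and $\alpha\neq1$, then $\mathcal T_{\pm2^\Z}$ has a $\Psi$-bound.
\end{thm}

We do not know whether the power $1/2$ is optimal. Part (a) is false for $\alpha=2$, where $L\log L$ is necessary (Remark~\ref{r:quad}). In particular, our method does not address the full quadratic operator of Theorem~\ref{t:FKL}.

\medskip
The argument has three parts.
\begin{inparaenum}
\item We use a Calder\'on--Zygmund decomposition refined by the height of $f$, as in \cite{FKL}. As in Seeger, Tao and Wright \cite{STW}, the scales nearest to each bad cube are estimated trivially. This reduces matters to a single-scale estimate, Lemma~\ref{l:main}, which is the main new result.
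\item If that estimate failed, H\"older's inequality would give many sums of phases $\sum\pm\lambda_i|x_i-y|^\alpha$ that resonate with $|f|$ on many small cubes. This step, and the Taylor expansion that follows it, are modelled on Vinogradov's method \cite[\S8.5]{IK}.
\item We show that a resonant sum can be continued from a small cube to a larger one in only a few ways. For non-polynomial $\alpha$, its values on the larger cube determine the points $x_i$. So there are too few resonant sums.
\end{inparaenum}

\section{Lemmas}

We need some facts about the phase $|y|^\alpha$, and a lower bound for polynomials on sets of small density.

\subsection{Notation}
The constants $c,C>0$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $n,\alpha,\psi$. A dyadic cube $Q$ has \emph{level $a$} if its side length is $\ell(Q)=2^{-a}$. We write $\langle f\rangle_Q=|Q|^{-1}\int_Q|f|$, and $M_{HL}$ for the Hardy--Littlewood maximal function. A function is \emph{$s$-spread} if $\langle f\rangle_Q\le1$ for all dyadic cubes of level $s$. It is then $s'$-spread for every $s'\le s$.

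The letters $M,N$ range over $1,2,4,8,\dots$. A number $u$ is in \emph{block $N$} if $2^{\lfloor N/2\rfloor}<u\le2^N$. The blocks partition $(1,\infty)$.

\subsection{Oscillatory Estimates}
The first lemma is a form of the large sieve.

\begin{lemma}\label{l:sieve}
Let $f$ be $s$-spread, let $q$ be a dyadic cube of side $\rho\ge2^{-s}$, and let $0<\eta<1$. The set of $\xi\in\R^n$ with
\[
|\xi|\le c\eta2^s,\qquad\Bigl|\int_qe(\xi\cdot y)f(y)\,dy\Bigr|\ge\eta|q|
\]
is covered by $O(\eta^{-2})$ cubes of side $1/\rho$.
\end{lemma}

\begin{proof}
Replace $f\mathbf 1_q$ by its mean value on each cube of level $s$, and call the result $g$. Then $|g|\le\mathbf 1_q$, and the integral changes by at most $\eta|q|/2$. Rescale so that $q=[0,1)^n$. Sobolev's inequality and Plancherel's theorem give
\[
\sum_\omega\sup_\omega|\widehat g|^2\lesssim\sum_{|\beta|\le n}\|\partial^\beta\widehat g\|_2^2\lesssim1,
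\]
where $\omega$ runs over the unit dyadic cubes. So $O(\eta^{-2})$ of them contain a point where $|\widehat g|\ge\eta/2$.
\end{proof}

The next lemma is the usual $TT^*$ estimate. It is needed only in the lacunary case.

\begin{lemma}\label{l:TT}
Let $n=1$ and $\alpha\ne1$. Let $|\lambda|$ be in block $N$, and let $0\le s\le2N$. If $f$ is $s$-spread and supported in $[0,1)$, then $\|T_{\lambda,0}f\|_1\lesssim2^{-s/16}$.
\end{lemma}

\begin{proof}
We may assume that $\psi$ is supported in $(0,\infty)$. The kernel of $T_{\lambda,0}^*T_{\lambda,0}$ is
\[
k(h)=\int e\bigl(\lambda((y+h)^\alpha-y^\alpha)\bigr)\psi(y+h)\overline{\psi(y)}\,dy.
\]
The first derivative of the phase has size comparable to $|\lambda h|$, and the second is $O(|\lambda h|)$. Integration by parts gives $|k(h)|\lesssim\min(1,|\lambda h|^{-1})$. Since $|\lambda|\gtrsim2^{s/4}$, we have $|k(h)|\lesssim2^{-s/8}$ for $|h|>2^{-s/8}$. The range $|h|\le2^{-s/8}$ contributes $O(2^{-s/8})$ to $\|T_{\lambda,0}f\|_2^2$, because $f$ is $s$-spread. Thus $\|T_{\lambda,0}f\|_2^2\lesssim2^{-s/8}$. The claim follows since $T_{\lambda,0}f$ has bounded support.
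\end{proof}

The following lemma is the only place where we use that $\alpha$ is non-polynomial.

\begin{lemma}\label{l:rank}
Let $\alpha$ be non-polynomial and $y_0\in\R^n$. Let $X$ be a subset of a line, with $1/8\le|x-y_0|\le2$ for all $x\in X$. Let $k\ge1$.

\textup{(a)} The Taylor polynomials of degree $k$ at $y_0$ of the functions $y\mapsto|x-y|^\alpha$, $x\in X$, span a space of dimension at most $2k+1$.

\textup{(b)} If $x_1,\dots,x_k\in X$ and $F(y)=\sum_i\gamma_i|x_i-y|^\alpha$, then
\[
|\gamma_1|\prod_{i=2}^k|x_1-x_i|\le C^k\max_{1\le|\beta|\le k}\frac{|\partial^\beta F(y_0)|}{\beta!}.
\]
\end{lemma}

\begin{proof}
(a) We have $\partial^\beta|z|^\alpha=|z|^{\alpha-2|\beta|}p_\beta(z)$, with $p_\beta$ a polynomial of degree at most $|\beta|$. Parametrize the line affinely by $t$. Every Taylor coefficient of order at most $k$ is then $|x(t)-y_0|^{\alpha-2k}$ times a polynomial in $t$ of degree at most $2k$. So the array of coefficients, indexed by $t$ and $\beta$, has rank at most $2k+1$.

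(b) Let $\mu$ be the maximum on the right. Suppose first that $n\ge2$. Identify a plane containing the line and $y_0$ with $\mathbb C$, so that $y_0=0$ and $x_i=z_i$. Put $w_i=-1/z_i$. Since $|z-z_i|^\alpha=((z-z_i)\overline{(z-z_i)})^{\alpha/2}$,
\[
\frac1{j!}\Bigl(\frac{\partial}{\partial z}\Bigr)^jF(0)=\binom{\alpha/2}{j}\sum_i\gamma_i|z_i|^\alpha w_i^j.
\]
For $1\le j\le k$ the left side is at most $C^j\mu$ in modulus. The binomial coefficient is at least $c^j$ in modulus, because $\alpha/2\notin\Z$. Hence
\[
\Bigl|\sum_i\gamma_i|z_i|^\alpha w_i^j\Bigr|\le C^k\mu,\qquad1\le j\le k.
\]
For $n=1$ the same follows using $d/dy$ and $\binom\alpha j$.

Combine these sums using the coefficients of the polynomial $w\prod_{i\ge2}(w-w_i)$, whose absolute values add up to at most $C^k$. Only the term $i=1$ survives. Since $|w_1-w_i|\ge|x_1-x_i|/4$, the claim follows.
\end{proof}

\subsection{A Remez Inequality}
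Let $P$ be a polynomial of degree at most $D$, where $D\ge1$, and let $y$ be a point of a cube $Q$. Lagrange interpolation in each variable gives the standard bound
\begin{equation}\label{e:coef}
\sum_\beta\frac{|\partial^\beta P(y)|}{\beta!}\,\ell(Q)^{|\beta|}\le C^D\sup_Q|P|.
\end{equation}
In particular, if $Q'$ is a cube containing $Q$, then
\begin{equation}\label{e:growth}
\sup_{Q'}|P|\le\bigl(C\ell(Q')/\ell(Q)\bigr)^D\sup_Q|P|.
\end{equation}

Call a dyadic cube $Q$ \emph{regular} for a set $G$ if $|G\cap Q|>0$ and
\[
\langle\mathbf 1_G\rangle_{Q'}\le\bigl(\ell(Q)/\ell(Q')\bigr)^{1/4}\langle\mathbf 1_G\rangle_Q\qquad\text{for all dyadic }Q'\subset Q.
\]

\begin{lemma}\label{l:chain}
Let $Q_{a_0}$ be a dyadic cube of level $a_0$ in which $G$ has density at least $\eta$, and let $a_1>a_0$. There are dyadic cubes $Q_{a_0}\supset Q_{a_0+1}\supset\dots\supset Q_{a_1}$, with $Q_a$ of level $a$, with the following property. For all but $4\log_2(1/\eta)$ values of $a$, the cube $Q_a$ is regular for $G$ and $\langle\mathbf 1_G\rangle_{Q_a}\ge\eta$.
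\end{lemma}

\begin{proof}
Start at $Q_{a_0}$. From a regular cube, move to a child in which $G$ has the largest density. From any other cube, move to a subcube that violates regularity. If that subcube lies $b$ levels down, the density grows by a factor of at least $2^{b/4}$. The density never decreases and never exceeds $1$. So the moves of the second kind cover at most $4\log_2(1/\eta)$ levels in total. Stop after passing level $a_1$, and take the ancestors of the last cube.
\end{proof}

Remez inequalities on sets of dimension greater than $n-1$ are known; see \cite{BB}. We prove the version that we need. Its constant does not depend on the density of $G$.

\begin{lemma}\label{l:remez}
If $Q$ is regular for $G$ and $P$ has degree at most $D$, then $|P|\ge C^{-D}\sup_Q|P|$ on at least half of $G\cap Q$.
\end{lemma}

\begin{proof}
Normalize $Q=[0,1)^n$ and $\sup_Q|P|=1$, and put $u=-\log|P|\ge0$. Let $\E_b$ be the conditional expectation onto the cubes of level $b$. Uniformly in $z\in\mathbb C$, the function $v(t)=\log|t-z|$ on $[0,1]$ satisfies
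\[
\sup v-\int_0^1v\lesssim1,\qquad\|v-\E_bv\|_1\lesssim(b+1)2^{-b}.
\]
The first bound is elementary. For the second, use the first bound, rescaled, on the intervals of level $b$ nearest to $\operatorname{Re}z$. On the others use $|v'(t)|\le|t-\operatorname{Re}z|^{-1}$.

On any axis-parallel line where $P$ does not vanish identically, $-u$ is a constant plus at most $D$ such functions. Applying the two bounds one coordinate at a time gives
\[
\int_Qu\lesssim D,\qquad\|u-\E_bu\|_{L^1(Q)}\lesssim D(b+1)2^{-b}.
\]
Let $w=\mathbf 1_{G\cap Q}/|G\cap Q|$. Regularity says that $\E_bw\le2^{b/4}$. Therefore
\[
\int uw=\int_Qu+\sum_{b\ge1}\int(\E_bu-\E_{b-1}u)\,\E_bw\lesssim D.
\]
Chebyshev's inequality finishes the proof.
\end{proof}

\section{Proof of the Main Theorem}

Group the modulations according to their oscillation at scale $2^j$:
\[
S_j^Nf=\sup\bigl\{|T_{\lambda,j}f|\,:\,\lambda\in\Lambda,\ |\lambda|2^{j\alpha}\text{ in block }N\bigr\}.
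\]
The main Lemma gives decay as soon as $f$ is spread over somewhat more than $\sqrt N$ scales.

\begin{lemma}\label{l:main}
Let $\alpha$ be non-polynomial, $\Lambda=\R$ and $0\le s\le2N$. If $f$ is $s$-spread and supported in $[0,1)^n$, then
\[
\|S_0^Nf\|_1\lesssim2^{-cs^2/N}\|f\|_1+2^{-cs}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:main}, assuming Lemma~\ref{l:main}]
Let $f$ be supported in a dyadic cube $I$ of side $2^j$. Suppose that $\langle f\rangle_Q\le1$ for all dyadic $Q$ of side $2^{j-s}$, where $0\le s\le2N$. We claim that
\begin{equation}\label{e:single}
\|S_j^Nf\|_1\lesssim\theta(s,N)\|f\|_1+N2^{-c_0s}|I|
\end{equation}
for some $c_0>0$. Here $\theta(s,N)=2^{-c_0s^2/N}$ in case (a), and $\theta=0$ in case (b). In case (a) this is Lemma~\ref{l:main}, rescaled. In case (b) it follows from Lemma~\ref{l:TT}, since $S_j^N$ then involves $O(N)$ values of $\lambda$. We will also use that, for fixed $\lambda$ and $N$, there are $O(N)$ integers $j$ with $|\lambda|2^{j\alpha}$ in block $N$.

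\smallskip
\emph{The $L^2$ bound.} Take $s=N$ in \eqref{e:single}. On functions supported in a unit cube, any linearization of $S_0^N$ maps $L^\infty$ to $L^1$ with norm $O(2^{-cN})$. It maps $L^1$ to $L^\infty$ with norm $O(1)$. Interpolating, summing over unit cubes and rescaling, we obtain $\|S_j^Ng\|_2\lesssim2^{-cN}\|g\|_2$.

Let $\varphi\in C_c^\infty$ have integral one, and let $A_j$ be convolution with $2^{-jn}\varphi(2^{-j}\cdot)$. An integration by parts gives $S_j^NA_jg\lesssim2^{-N/2}M_{HL}g$. The kernels in $S_j^N$ have gradient $O(2^{N-j-jn})$, so $S_j^N(g-A_{j-2N}g)\lesssim2^{-N}M_{HL}g$. By Plancherel's theorem,
\[
\sum_j\|(A_{j-2N}-A_j)g\|_2^2\lesssim N\|g\|_2^2.
\]
Hence $\|\sup_jS_j^Ng\|_2\lesssim2^{-cN}\|g\|_2$. Since $\mathcal T_\Lambda g\lesssim\sum_NN\sup_jS_j^Ng$, the operator $\mathcal T_\Lambda$ is bounded on $L^2$.

\smallskip
\emph{The decomposition.} As $\Phi$ and $\Psi$ are doubling, it is enough to estimate $|\{\mathcal T_\Lambda f>C\}|$ for one large constant $C$. Let $\mathcal Q$ be the maximal dyadic cubes with $\langle f\rangle_Q>1$. Let $f_M$ be the restriction of $f$ to the set where $|f|$ is in block $M$. It is supported in the cubes of $\mathcal Q$. Put
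\[
b_k^M=\sum_{Q\in\mathcal Q\,:\,\ell(Q)=2^k}\Bigl(f_M-\frac1{|Q|}\int_Qf_M\Bigr)\mathbf 1_Q,\qquad g=f-\sum_{M,k}b^M_k.
\]
Then $\|g\|_2^2\lesssim\|f\|_1$, so the $L^2$ bound handles $g$. Moreover,
\[
|b_k^M|\le2^{M+1},\qquad\sum_k\|b_k^M\|_1\le2\|f_M\|_1,
\]
and $\langle b_k^M\rangle_Q\lesssim1$ on dyadic cubes of side $2^k$. The set $\bigcup_{\mathcal Q}3Q$ has measure $O(\|f\|_1)$. Off this set,
\begin{equation}\label{e:bad}
\mathcal T_\Lambda(f-g)\le\sup_{\lambda\in\Lambda}\sum_M\sum_{s\ge1}\sum_N\ \sum_{j\,:\,|\lambda|2^{j\alpha}\text{ in block }N}|T_{\lambda,j}b^M_{j-s}|.
\end{equation}
Fix $M$, and set $s_0=(8/c_0)\log_2(2M)$. We split the remaining terms into three classes.

\smallskip
\emph{Terms with $s\le s_0$.} These are dominated by $\sum_{s\le s_0}\sum_j|\psi_j|*|b^M_{j-s}|$. This function has $L^1$ norm $\lesssim\log(2M)\|f_M\|_1$.

\smallskip
\emph{Terms with $s>s_0$ and $s\ge2N$.} The kernel of $T_{\lambda,j}$ has gradient $O(2^{s/2-j-jn})$, and $b^M_{j-s}$ has mean zero on cubes of side $2^{j-s}$. Uniformly in $\lambda$, therefore,
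\[
|T_{\lambda,j}b^M_{j-s}|\lesssim2^{-s/2}\,2^{-jn}\mathbf 1_{\{|y|\le C2^j\}}*|b^M_{j-s}|.
\]
Summed over $j$ and $s$, this has $L^1$ norm $\lesssim\|f_M\|_1$.

\smallskip
\emph{Terms with $s_0<s<2N$.} Set $\tau=s$ if $N\le2M/c_0$, and $\tau=N$ otherwise. Write $b=b^M_{j-s}$. For every dyadic cube $I$ of side $2^j$,
\begin{equation}\label{e:local}
\|S_j^N(b\mathbf 1_I)\|_1\lesssim\theta(\tau,N)\|b\mathbf 1_I\|_1+N2^{-c_0\tau/2}|I|.
\end{equation}
If $N\le2M/c_0$, this is \eqref{e:single}. Otherwise, apply \eqref{e:single} to $2^{-M-1}b\mathbf 1_I$, with $N$ in place of $s$.

Summing over the pairs $(s,N)$ in this class gives
\begin{equation}\label{e:sums}
\sum_{s,N}N2^{-c_0\tau/4}\lesssim M^{-1},\qquad\sum_{s,N}2^{-c_0\tau^2/N}\lesssim\sqrt M.
\end{equation}
The first bound follows from the choice of $s_0$. The second follows from $\sum_s2^{-c_0s^2/N}\lesssim\sqrt N$. In both, the terms with $N>2M/c_0$ decay geometrically.

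Call $I$ \emph{light} if $\langle b\rangle_I\le2^{-c_0\tau/4}$. The light cubes contribute $O(2^{-c_0\tau/4})$ to $|T_{\lambda,j}b|$ at every point, and there are $O(N)$ relevant $j$ for each $\lambda$. By \eqref{e:sums}, their total contribution is $O(1/M)$ pointwise.

For the other cubes, the right side of \eqref{e:local} is at most
\[
\bigl(\theta(\tau,N)+N2^{-c_0\tau/4}\bigr)\|b\mathbf 1_I\|_1.
\]
Sum this over $I$ and all $j\in\Z$, and then over $(s,N)$. By \eqref{e:sums}, the result is $O(\sqrt M\|f_M\|_1)$ in case (a), and $O(\|f_M\|_1)$ in case (b).

\smallskip
Now sum over $M$. The right side of \eqref{e:bad} is at most $C+h$. In case (a),
\[
\|h\|_1\lesssim\sum_M\sqrt M\|f_M\|_1\lesssim\int\Phi(|f|).
\]
In case (b), $\|h\|_1\lesssim\sum_M\log(2M)\|f_M\|_1\lesssim\int\Psi(|f|)$. Chebyshev's inequality completes the proof.
\end{proof}

For the applications, fix a smooth radial $\chi$ supported in $\{1/4\le|y|\le1\}$, with $\sum_j\chi(2^{-j}y)=1$ for $y\ne0$.

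\begin{proof}[Proof of Theorem~\ref{t:H}]
Decompose $1/y$ using $\chi$. Replacing the sharp truncation by a restriction on $j$ costs $O(M_{HL}f)$. So does replacing $e(\lambda[y]^\alpha)$ by $1$ on the scales with $|\lambda|2^{j\alpha}\le1$. Those scales are then controlled by $M_{HL}$ and the maximal Hilbert transform, both of weak type $(1,1)$. The other scales are controlled by $\mathcal T_{\pm\Lambda}f$, for the two functions $\psi(y)=y^{-1}\chi(y)\mathbf 1_{\pm y>0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:BR}]
The kernel of $B_1$ is a constant multiple of $|y|^{1/2-n}J_{n-1/2}(2\pi|y|)$; see \cite[Ch.~IV]{SWe}. It is bounded, and for $|y|\ge1$ it equals
\[
\sum_\pm c_\pm e(\pm|y|)|y|^{-n}+O(|y|^{-n-1}).
\]
Hence $B_*f\lesssim\mathcal T_\R f+M_{HL}f$ on $\R^n$, with $\alpha=1$ and $\psi(y)=|y|^{-n}\chi(y)$. For $n\ge2$ this $\alpha$ is non-polynomial, so Theorem~\ref{t:main} applies.

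We pass to $\T^n$ by the usual transference argument \cite{KT}. Fix a finite set of radii and a trigonometric polynomial $f$. Let $\zeta$ be a Schwartz function with $|\zeta|\le1=\zeta(0)$ and $\widehat\zeta$ compactly supported. The multipliers are continuous, so as $h\to0$,
\[
B_R\bigl(f\,\zeta(h\,\cdot)\bigr)(x)-\zeta(hx)B_Rf(x)\to0\quad\text{uniformly on }\R^n.
\]
Apply the bound on $\R^n$ to $f\zeta(h\,\cdot)$, and use $\Phi(|\zeta|u)\le|\zeta|\Phi(u)$. Multiplying by $h^n$ and letting $h\to0$ gives the $\Phi$-bound on $\T^n$ for $f$, uniformly in the set of radii.

For general $f$, apply this to the Fej\'er means of $f$, which do not increase $\int\Phi(|f|/t)$ because $\Phi$ is convex. Then let the set of radii increase to the positive rationals.

Finally, $B_Rg\to g$ everywhere for smooth compactly supported $g$. For each $t>0$, such a $g$ can be chosen with $\int\Phi(|f-g|/t)$ arbitrarily small. Almost everywhere convergence follows.
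\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:growth}]
Let $\|f\|_1=1$. Take a de la Vall\'ee Poussin mean $g_N$ of $f$ with $B_Rf=B_Rg_N$ for $R\le2^N$, and with $\|g_N\|_1\lesssim1$ and $\|g_N\|_\infty\lesssim2^{nN}$. By Theorem~\ref{t:BR},
\[
\Bigl|\Bigl\{\sup_{R\le2^N}|B_Rf|>N^\gamma\Bigr\}\Bigr|\lesssim N^{1/2-\gamma}.
\]
This is summable over $N=1,2,4,\dots$. The Borel--Cantelli lemma gives $B_Rf=O((\log R)^\gamma)$ almost everywhere. Since $\gamma>1/2$ is arbitrary, $O$ improves to $o$.
\end{proof}

\begin{remark}\label{r:quad}
Let $n=1$, $\alpha=2$ and $0\le\psi\not\equiv0$. For large $L$, take
\[
f=L^3\sum_{|k|\le2L}\mathbf 1_{[k,k+L^{-3}]}.
\]
Given $|x|\le L$, Dirichlet's theorem provides an integer $1\le\lambda\le100L$ with $2\lambda x$ within $1/(100L)$ of an integer. On the part of the support of $f$ where $|x-y|\le L$, the phase $\lambda(x-y)^2$ is then within $1/20$ of a constant, modulo $1$. So $\mathcal T_\R f\gtrsim\log L$ on $[-L,L]$. This rules out any $\Theta$-bound with $\Theta(u)=o(u\log u)$.
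\end{remark}

\section{Proof of Lemma~\ref{l:main}}

We use a small constant $\varepsilon\le1/100$, chosen at the end, and put $\kappa=\varepsilon^2$. A constant $K$ is then taken large in terms of $\varepsilon$. Apart from the final bound of the Lemma, the constants $c,C$ and the implied constants in this section are independent of $\varepsilon$ and $K$.

Decreasing $s$ preserves the hypothesis, so at the cost of the constant in the exponent we may assume that $s\le\kappa N$. Since $\|S^N_0f\|_1\lesssim\|f\|_1$, we may also assume that
\[
s^2\ge KN,\qquad\|f\|_1\ge2^{-\kappa s}.
\]
In particular $s\ge K$. Define
\begin{gather*}
a_0=\lceil\varepsilon s\rceil,\qquad a_1=\lfloor s/4\rfloor,\qquad\rho=2^{-\lfloor s/2\rfloor},\qquad W=2^{s/32},\\
m=2\Bigl\lfloor\frac N{64a_0}\Bigr\rfloor,\qquad D=\Bigl\lceil\frac{4N}{a_0}\Bigr\rceil,\qquad\delta=2^{-\kappa s/m},\qquad\eta=2^{-4\kappa s}.
\end{gather*}
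Then
\begin{equation}\label{e:sizes}
\frac N{128\varepsilon s}\le m\le\frac N{32a_0},\qquad2m\le D\le\frac{5N}{\varepsilon s}\le\frac{5s}{\varepsilon K}.
\end{equation}
By the choice of $K$, every factor $C^D$ or $C^m$ below is at most $2^{\kappa s}$.

We will show that
\begin{equation}\label{e:goal}
|\{S_0^Nf>\delta\|f\|_1\}|\le\delta.
\end{equation}
This suffices, because $S_0^Nf$ is $O(\|f\|_1)$ and has bounded support, while $\delta\le2^{-\kappa\varepsilon s^2/N}$. Suppose that \eqref{e:goal} fails.

\subsection*{Resonant sums}
Choose $\lambda(x)$ measurably on the set in \eqref{e:goal}. Split $[0,1)^n$ into $O(1)$ dyadic cubes of diameter at most $1/8$. By pigeonholing and Fubini's theorem, there are one such cube $Q_*$, a line $x(t)=(t,x')$, and a set $A\subset\R$ with $|A|\gtrsim\delta$, such that
\[
\bigl|T_{\lambda(x(t)),0}(f\mathbf 1_{Q_*})(x(t))\bigr|\gtrsim\delta\|f\|_1,\qquad t\in A.
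\]
It follows that $1/8\le|x(t)-y|\le2$ for $t\in A$ and $y\in Q_*$. Write
\[
\phi_t(y)=\lambda(x(t))\,|x(t)-y|^\alpha.
\]

Let $q$ run over the dyadic subcubes of $Q_*$ of side $\rho$. Freezing $\psi(x(t)-y)$ on each $q$ costs $O(\rho\|f\|_1)$, which is negligible. So $\sum_q|\int_qe(\phi_t)f|\gtrsim\delta\|f\|_1$ for $t\in A$. Averaging over $t$, with suitable unimodular $u_q(t)$, gives
\[
\sum_q\int_q\bigl|\E_{t\in A}\,u_q(t)e(\phi_t(y))\bigr|\,|f(y)|\,dy\gtrsim\delta\|f\|_1.
\]
Apply H\"older's inequality with the even exponent $m$, and expand. For $\bt=(t_1,\dots,t_m)\in A^m$ put $F_\bt=\sum_{i=1}^m(-1)^i\phi_{t_i}$. We obtain
\[
\E_{\bt\in A^m}\sum_q\Bigl|\int_qe(F_\bt)|f|\Bigr|\ge(c\delta)^m\|f\|_1\ge2^{-3\kappa s}.
\]

Let $G_\bt$ be the union of the cubes $q$ with
\begin{equation}\label{e:res}
\Bigl|\int_qe(F_\bt)|f|\Bigr|\ge\eta|q|.
\end{equation}
Since $\int_q|f|\le|q|$, the sum over $q$ above is at most $\eta+|G_\bt|$. Hence $|G_\bt|\ge\eta$ for a proportion at least $2\eta$ of the tuples. The proportion of tuples with two entries within $\eta^2$ of each other is $O(m^2\eta^2/\delta)$, which is at most $\eta$. Also $|A|^m\ge\eta$. So the tuples with $|G_\bt|\ge\eta$ and $\eta^2$-separated entries form a set of Lebesgue measure at least $\eta^2$.

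For each such tuple, pick a cube $Q_{a_0}\subset Q_*$ of level $a_0$ in which $G_\bt$ has density at least $\eta$. Apply Lemma~\ref{l:chain} to obtain a chain $Q_{a_0}\supset\dots\supset Q_{a_1}$. Call a level $a$ \emph{good} if $Q_a$ is regular for $G_\bt$ and $G_\bt$ has density at least $\eta$ in $Q_a$. At most $16\kappa s$ levels are not good.

Now pigeonhole the chain, the set of good levels, and an interval of length $\eta^2/2$ containing each $t_i$. There are at most $2^{Cs}(C\eta^{-2})^m\le2^{CN}$ choices. We get a set of tuples $\mathcal S_0$ sharing all these data, with
\[
|\mathcal S_0|\ge2^{-CN}.
\]

\subsection*{Taylor polynomials}
Let $y_0$ be the center of $Q_{a_1}$. Let $P_\bt$ be the Taylor polynomial of $F_\bt$ at $y_0$ of degree $D$, with its constant term removed. By analyticity,
\[
|\partial^\beta F_\bt(y_0)|/\beta!\le m2^NC^{|\beta|+1}.
\]
Since $a_0D\ge4N$, it follows that
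\begin{equation}\label{e:taylor}
|F_\bt-F_\bt(y_0)-P_\bt|\le2^{-N}\quad\text{on }Q_{a_0}.
\end{equation}
By Lemma~\ref{l:rank}(a), the polynomials $P_\bt$ span a real vector space $\mathcal V$ of dimension $d\le2D+1$. On $\mathcal V$ define the norms
\[
\|P\|_a=\rho\sup_{Q_a}|\nabla P|_\infty,\qquad a_0\le a\le a_1,
\]
where $|\cdot|_\infty$ is the maximum norm on $\R^n$. Call $\mathcal S\subset\mathcal S_0$ \emph{tight at level $a$} if $\|P_\bt-P_{\bt'}\|_a\le W$ for all $\bt,\bt'\in\mathcal S$.

On the smallest cube a much lower degree suffices. Let $D_0=\lceil4N/a_1\rceil$, so that $D_0\lesssim N/s$. The terms of $P_\bt$ of degree greater than $D_0$ contribute at most $1$ to $\|P_\bt\|_{a_1}$. By Lemma~\ref{l:rank}(a), the remaining part lies in a ball of radius $Cm2^N$ in a space of dimension at most $2D_0+1$. This ball is covered by $2^{CND_0}$ unit balls. So there is a set $\mathcal S_1\subset\mathcal S_0$, tight at level $a_1$, with
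\begin{equation}\label{e:S1}
|\mathcal S_1|\ge2^{-CN^2/s}.
\end{equation}

\subsection*{Continuation}
We now carry tightness from level $a_1$ to level $a_0$. Put $g=\lfloor s/(64D)\rfloor$, which is at least $2$ by \eqref{e:sizes}. By \eqref{e:growth},
\begin{equation}\label{e:W}
\|P\|_{a'}\le W\|P\|_a,\qquad a-g\le a'\le a.
\end{equation}
The next lemma is the heart of the proof. At a good level, resonance removes this factor $W$ at a small fraction of the trivial cost.

\begin{lemma}\label{l:step}
Let $\mathcal S$ be tight at level $a$, and let $\max(a_0,a-g)\le a'<a$. There is a set $\mathcal S'\subset\mathcal S$, tight at level $a'$, with $|\mathcal S'|\ge2^{-CsD}|\mathcal S|$. If $a'$ is good, we can arrange that $|\mathcal S'|\ge2^{-C\kappa sD}|\mathcal S|$.
\end{lemma}

\begin{proof}
By \eqref{e:W}, all differences $P_\bt-P_{\bt'}$ with $\bt,\bt'\in\mathcal S$ lie in
\[
\mathcal K_0=\{P\in\mathcal V:\|P\|_{a'}\le W^2\}.
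\]
This ball is covered by $(CW)^d$ balls of radius $W/2$, which proves the first claim.

Suppose that $a'$ is good. We construct points $y_1,y_2,\ldots\in Q_{a'}$ and sets $\mathcal S=\mathcal S^0\supset\mathcal S^1\supset\cdots$. They will have the property that all differences from $\mathcal S^l$ lie in the symmetric convex body
\[
\mathcal K_l=\{P\in\mathcal K_0:\ \rho|\nabla P(y_i)|_\infty\le1\text{ for }1\le i\le l\}.
\]
If $\|P\|_{a'}\le W$ for every $P\in\mathcal K_l$, we stop and take $\mathcal S'=\mathcal S^l$. Otherwise, fix $P\in\mathcal K_l$ with $\|P\|_{a'}>W$.

Apply Lemma~\ref{l:remez} to the partial derivative of $P$ with the largest supremum on $Q_{a'}$. For every $\bt\in\mathcal S^l$, the inequality
\begin{equation}\label{e:big}
\rho|\nabla P(y)|_\infty\ge C^{-D}W\ge W^{1/2}
\end{equation}
holds on at least half of $G_\bt\cap Q_{a'}$, and this set has density at least $\eta$ in $Q_{a'}$. By Fubini's theorem, some point $y_{l+1}$ satisfying \eqref{e:big} lies in $G_\bt$ for a proportion at least $\eta/2$ of the tuples in $\mathcal S^l$. Keep only those tuples, and fix one of them, $\bt^0$. Let $q$ be the cube of side $\rho$ containing $y_{l+1}$, and put
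\[
\xi_\bt=\nabla(P_\bt-P_{\bt^0})(y_{l+1}).
\]
Then $|\xi_\bt|_\infty\le W^2/\rho\le2^{9s/16}$.

By \eqref{e:coef}, the second derivatives of $P_\bt-P_{\bt^0}$ are at most $C^D2^{a_1}W^2/\rho$ on $Q_{a'}$. Together with \eqref{e:taylor}, this shows that
\[
F_\bt(y)=F_{\bt^0}(y)+\xi_\bt\cdot y+\text{const}+O(2^{-s/8}),\qquad y\in q.
\]
The cube $q$ satisfies \eqref{e:res}, so
\[
\Bigl|\int_qe(\xi_\bt\cdot y)\,e(F_{\bt^0}(y))|f(y)|\,dy\Bigr|\ge\tfrac12\eta|q|.
\]
The function $e(F_{\bt^0})|f|$ is $s$-spread and does not depend on $\bt$. By Lemma~\ref{l:sieve}, the vectors $\xi_\bt$ lie in $O(\eta^{-2})$ cubes of side $1/\rho$. Let $\mathcal S^{l+1}$ consist of the tuples belonging to the most popular cube. Its differences lie in $\mathcal K_{l+1}$, and
\[
|\mathcal S^{l+1}|\gtrsim\eta^3|\mathcal S^l|.
\]

It remains to bound the number of steps. Consider the translates
\[
\mathcal K_{l+1}+3kW^{-1/2}P,\qquad k\in\Z,\quad0\le k\le W^{1/2}/3.
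\]
They are disjoint by \eqref{e:big}, and they lie in $2\mathcal K_l$. Hence
\[
\operatorname{vol}\mathcal K_{l+1}\le3\cdot2^dW^{-1/2}\operatorname{vol}\mathcal K_l\le W^{-1/4}\operatorname{vol}\mathcal K_l.
\]
On the other hand, every $\mathcal K_l$ contains $W^{-2}\mathcal K_0$. So the process stops after at most $8d$ steps, and
\[
|\mathcal S'|\ge(c\eta^3)^{8d}|\mathcal S|\ge2^{-C\kappa sD}|\mathcal S|.\qedhere
\]
\end{proof}

Start from $\mathcal S_1$ and $a=a_1$, and apply Lemma~\ref{l:step} repeatedly while $a\ge a_0+g$. Choose $a'$ to be a good level in $[a-g,a-g/2]$ if there is one, and $a'=a-g$ if there is not.

There are $O(s/g)=O(D)$ steps in all. Each step of the second kind accounts for at least $g/2$ levels that are not good, and no level is counted twice. So there are $O(\kappa D)$ steps of that kind. The total loss in measure is therefore at most $2^{C\kappa sD^2}$. By \eqref{e:sizes} and $\kappa=\varepsilon^2$, we have $\kappa sD^2\le25N^2/s$.

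Combining this with \eqref{e:S1}, and using \eqref{e:W} once more, we obtain a set $\mathcal S_2\subset\mathcal S_0$ with
\begin{gather}
\label{e:lower}|\mathcal S_2|\ge2^{-C_1N^2/s},\\
\label{e:top}\|P_\bt-P_{\bt'}\|_{a_0}\le W^2\qquad\text{for }\bt,\bt'\in\mathcal S_2.
\end{gather}
The constant $C_1$ is independent of $\varepsilon$.

\subsection*{Recovering the points}
Let $\bt,\bt'\in\mathcal S_2$. For $1\le|\beta|\le2m$, the bounds \eqref{e:coef}, \eqref{e:top} and \eqref{e:sizes} give
\[
\frac{|\partial^\beta(F_\bt-F_{\bt'})(y_0)|}{\beta!}\le C^D\rho^{-1}W^2\,2^{2ma_0}\le2^{s+N/16}\le2^{N/8}.
\]
The function $F_\bt-F_{\bt'}$ has the form considered in Lemma~\ref{l:rank}(b), with $k=2m$. Fix $i$, and let $x(t_i)$ play the role of $x_1$. Its coefficient has modulus at least $2^{\lfloor N/2\rfloor}$. By the choice of $\mathcal S_0$, every $t_l$ and $t_l'$ with $l\ne i$ is at distance at least $\eta^2/2$ from $t_i$. Hence
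\[
2^{\lfloor N/2\rfloor}\,(\eta^2/2)^{2m}\,|t_i-t_i'|\le C^{2m}2^{N/8}.
\]
Since $\eta^{-4m}=2^{16\kappa sm}\le2^{\varepsilon N/2}$, this gives $|t_i-t_i'|\le2^{-N/4}$ for every $i$. By \eqref{e:sizes},
\[
|\mathcal S_2|\le2^{-Nm/4}\le2^{-N^2/(512\varepsilon s)}.
\]
For $\varepsilon<1/(512C_1)$, this contradicts \eqref{e:lower}. So \eqref{e:goal} holds, and Lemma~\ref{l:main} is proved.\qed

\end{document}
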